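\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\kk}{\mathfrak k}
\newcommand{\pp}{\mathfrak p}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}

\title{Deforming $\SO(3)$--representations of knot groups in $\SL(3,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

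\begin{document}

\begin{abstract}
We prove that the group of every nontrivial knot in $S^3$ has a Zariski dense representation in $\SL(3,\R)$. More precisely, there is a continuous family of such representations converging to an irreducible $\SO(3)$--representation. The same holds with $\SU(3)$ in place of $\SL(3,\R)$. Nothing is assumed about the Alexander polynomial, about essential surfaces, or about smoothness of the representation variety. The proof is a parity argument in instanton Floer theory.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns representations of knot groups in noncompact real Lie groups. Kronheimer and Mrowka proved that every nontrivial knot group has an irreducible representation in the compact group $\SU(2)$ \cite{KM04}. For the split group $\SL(2,\R)$, the general existence theorems of \cite{FK,DR,Liu} require the Alexander polynomial to have a suitable zero. We show that in one dimension higher, no hypothesis on a nontrivial knot is needed.

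\begin{theorem}\label{main}
Let $G$ be $\SL(3,\R)$ or $\SU(3)$. For every nontrivial knot $K\subset S^3$, there is a continuous path of representations
$$\rho_s\colon\pi_1(S^3\setminus K)\to G,\qquad s\in[0,1],$$
such that $\rho_0$ is an irreducible $\SO(3)$--representation and $\rho_s$ has Zariski dense image for every $s>0$.
\end{theorem}

The content of the theorem is the Zariski density. A Zariski dense subgroup of $\SL(3,\R)$ is unbounded and irreducible, and preserves no nonzero quadratic form. So the representations $\rho_s$ do not come from $\SU(2)$ or $\SL(2,\R)$. A Zariski dense subgroup of $\SU(3)$ is dense in the usual topology.

Theorem \ref{main} is a case of the following criterion, in which $I_*$ denotes Floer's instanton homology.

\begin{theorem}\label{criterion}
Let $G$ be $\SL(3,\R)$ or $\SU(3)$. Let $Y$ be an integral homology $3$--sphere with $I_*(Y;\F_2)\neq0$, and let $J\subset Y$ be a knot which normally generates $\pi_1(Y)$. Then $\pi_1(Y\setminus J)$ has a continuous family of Zariski dense $G$--representations converging to an irreducible $\SO(3)$--representation of $\pi_1(Y)$.
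\end{theorem}

Strong approximation gives a consequence for finite quotients.

\begin{corollary}\label{finite}
The group of every nontrivial knot in $S^3$ surjects onto $\SL(3,\F_p)$ for all $p$ in a set of primes of positive density.
\end{corollary}

\subsection*{Ingredients}
Our starting point is Liu's theorem \cite{Liu}, which deforms $\SO(2)$--representations in $\SL(2,\R)$ without any transversality assumption. His proof uses an involution and a local intersection number modulo $2$. We use the involution $g\mapsto(g^{\mathrm T})^{-1}$ of $G$, whose fixed subgroup is $\SO(3)$. For a general knot, no intersection number is known to be odd, so we work with a local Floer complex instead.

Write a $G$--connection on $Y$ as an $\SO(3)$--connection plus a normal field. We perturb its Chern--Simons functional by $\eta$ times a function of the holonomy along $J$ which is odd under the involution. Suppose that there are no Zariski dense deformations. Then the flat $\SO(3)$--connections form an isolated critical set for $\eta=0$, and there are no critical points nearby for small $\eta\neq0$ (Lemma \ref{dichotomy}).

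We switch on the perturbation during $m$ long time intervals, with independent strengths $\eta_1,\ldots,\eta_m$. The involution acts on the resulting spaces of flow lines, reversing every $\eta_j$. Counting boundary points of the $1$--dimensional quotients, as in a proof of the Borsuk--Ulam theorem, shows that the local Floer complex is contractible. This contradicts $I_*(Y;\F_2)\neq0$. The use of a long time interval to produce a critical point goes back to Gromov \cite{Gr}.

The main difficulty is that the flat connections may form a singular space of large dimension. The normal Hessians then form a family of self-adjoint operators with an index in $KO^1$. Seidel and Smith \cite{SS} and Large \cite{La} showed that such a class can obstruct Smith theory for Floer homology. We prove that in our situation the index has odd order, once the connections are framed at a point (Lemma \ref{odd}). This uses James's $2$--primary fibration for $\Omega S^3$. The index can therefore be killed by a map of odd degree, which does not affect counts modulo $2$.

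\subsection*{Organization}
Section \ref{Sec-background} gives background. Section \ref{Sec-reps} is algebraic, and Section \ref{Sec-Floer} recalls the Floer theory that we use. Section \ref{Sec-functional} studies the perturbed functional, and Section \ref{Sec-spectral} treats the index of the normal Hessians. The results above are proved in Section \ref{Sec-deform}. Section \ref{Sec-discussion} poses some questions.

\section{Background}\label{Sec-background}

Reid asked whether every nontrivial knot group has an irreducible $\SL(2,\R)$--representation; see \cite[Section 1]{DR} and \cite[Section 2]{Liu}. Frohman and Klassen obtain one from a simple zero of the Alexander polynomial on the unit circle \cite{FK}. Dunfield and Rasmussen obtain one for small knots with nonconstant signature function \cite{DR}. Liu obtains one from any zero of odd order on the unit circle \cite{Liu}. Theorem \ref{main} answers the analogue of Reid's question for $\SL(3,\R)$. It makes no assertion about $\SL(2,\R)$.

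In higher rank, deformations have been constructed under cohomological hypotheses which make the base point smooth. Examples are the metabelian representations in \cite{BHJ,BF} and the symmetric powers of a hyperbolic holonomy in \cite{MFP}. Smoothness cannot be expected in general, because representation varieties of $3$--manifold groups can have essentially arbitrary singularities \cite{KaM}. Daemi, Iida and Scaduto prove that every nontrivial knot group has a nonabelian $\SU(3)$--representation whose meridian eigenvalues are the three cube roots of unity \cite{DIS}. Their statement does not exclude an image in $\SO(3)$. Conversely, we do not prescribe the meridian.

The following is the only fact about knots that we need.

\begin{theorem}[Floer; Kronheimer--Mrowka]\label{nonvanishing}
If $K\subset S^3$ is a nontrivial knot, then its $1$--surgery satisfies $I_*(S^3_1(K);\F_2)\neq0$.
\end{theorem}

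Indeed, Floer's exact triangle \cite{BD} identifies $I_*(S^3_1(K))$ with the instanton homology of the admissible bundle on $S^3_0(K)$. The latter is nonzero over $\C$ \cite[Theorem 7.21 and Corollary 7.22]{KM10}. The statement over $\F_2$ follows by universal coefficients.

\section{Representations near $\SO(3)$}\label{Sec-reps}

\begin{notation}
Let $\kk$ be the space of real skew-symmetric $3\times3$ matrices, and let $\pp$ be the space of real traceless symmetric ones. Both carry the inner product $\tr(XX'^{\mathrm T})$. Set $\zeta=1$ if $G=\SL(3,\R)$, and $\zeta=\sqrt{-1}$ if $G=\SU(3)$. Set $\epsilon=\zeta^2$. The Lie algebra of $G$ is $\kk\oplus\zeta\pp$.
\end{notation}

Call a representation in $\SO(3)$ \emph{large} if its image is dense or icosahedral. Then $\C^3$, $\kk_\C$ and $\pp_\C$ are irreducible modules. All other proper closed subgroups of $\SO(3)$ are solvable, so every nontrivial $\SO(3)$--representation of a perfect group is large. Note also that a subgroup of $G$ is Zariski dense exactly when it is Zariski dense in $\SL(3,\C)$.

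\begin{lemma}\label{algebra}
Let $\Pi$ be a finitely generated group, and let $\rho_0\colon\Pi\to\SO(3)$ be large. A representation $\rho\colon\Pi\to G$ sufficiently close to $\rho_0$ fails to be Zariski dense if and only if it preserves a nonzero symmetric bilinear form on $\C^3$. Such a form can be scaled so as to tend to the standard form as $\rho\to\rho_0$.
\end{lemma}

\begin{proof}
The ``if'' part is clear. The last assertion follows from Schur's lemma, by taking limits of invariant forms of norm one.

For the converse, let $\rho_i\to\rho_0$ with no $\rho_i$ Zariski dense. It suffices to find invariant forms along a subsequence. Let $\mathfrak h_i\subset\mathfrak{sl}(3,\C)$ be the Lie algebra of the Zariski closure of $\rho_i(\Pi)$. We may assume that $\mathfrak h_i$ converges in a Grassmannian. The limit is a proper $\rho_0$--invariant subalgebra. Since $\pp_\C$ is not a subalgebra, the limit is $\kk_\C$ or $0$.

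In the first case, $\mathfrak h_i$ is eventually semisimple of dimension $3$ and irreducible on $\C^3$. It therefore preserves a nondegenerate symmetric form, unique up to scale, and these forms converge projectively to the standard one. Each $\rho_i(\gamma)$ normalizes $\mathfrak h_i$, so it multiplies the form by a cube root of unity. On a finite generating set, these factors tend to $1$. Hence they eventually equal $1$.

In the second case, $\rho_i(\Pi)$ is finite. By Jordan's theorem, it has a normal abelian subgroup of bounded index. If that subgroup is not scalar, the traceless part of its linear span is a $\rho_i$--invariant subspace of $\mathfrak{sl}(3,\C)$ of dimension $1$ or $2$. This is impossible for large $i$, since $\rho_0$ has no such subspace. Thus the images have bounded order, and we may assume that all $\rho_i$ have the same kernel. Characters of a fixed finite group are discrete, so $\rho_i$ is eventually conjugate to $\rho_0$.
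\end{proof}

\section{Local Floer complexes}\label{Sec-Floer}

From now on, $Y$ is an oriented integral homology $3$--sphere with a Riemannian metric and a base point $y_0$. We identify $\mathfrak{su}(2)$ with $\kk$, so that $\SU(2)$--connections act on the trivial bundles with fibers $\R^3$ and $\pp$. Fix an integer $k\geq4$. Unlabeled norms and inner products are those of $L^2(Y)$.

Let $\B$ be the space of irreducible $\SU(2)$--connections of class $L^2_k$, modulo gauge transformations \emph{of degree zero}. The Chern--Simons functional, normalized by $d\,\CS_A(a)=-\int_Y\tr(F_A\wedge a)$, is real valued on $\B$ and has gradient $*F_A$. Let $Z_c\subset\B$ be the set of flat connections with $\CS=c$. Each $Z_c$ is compact, and is open in the set of flat connections. Up to deck translation, only finitely many $Z_c$ are nonempty.

We use the standard foundations of the theory \cite{Fl}, \cite[Chapters 3--5]{Do}, \cite[Section 3]{KM11}, in the following form.

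\begin{enumerate}
\item[(F1)] There is a Banach space of holonomy perturbations $\pi$, giving functionals $\CS_\pi$. As $\pi\to0$, the gradient of $\CS_\pi-\CS$ tends to zero in each Sobolev norm, uniformly on bounded sets. There are arbitrarily small \emph{regular} $\pi$. For these, the critical points are nondegenerate and the spaces of trajectories are cut out transversely.
\item[(F2)] For small regular $\pi$, the critical points in $\B$ generate a $\Z$--graded complex over $\F_2$, of finite dimension in each degree. Its homology is the periodic extension of $I_*(Y;\F_2)$.
\item[(F3)] For small $\pi$, every critical point is as close as we wish to some $Z_c$. A trajectory between two critical points near $Z_c$ has small energy and stays as close as we wish to $Z_c$. Such trajectories do not bubble. Their moduli spaces are compactified by broken trajectories, and the gluing theorem describes the ends.
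\end{enumerate}

Let $C(c)$ be the complex generated by the critical points near $Z_c$, whose differential counts trajectories between them.

We also need a framed version, which is the Morse complex of a fiber bundle; compare \cite{Hu}, \cite[Section 7.3]{Do} and \cite{ME}. Let $\widetilde\B\to\B$ be the principal $\SO(3)$--bundle of pairs $(A,g)$, where $g$ is a frame at $y_0$. Choose a smooth vertical vector field $v$ on $\widetilde\B$. In a trivialization near each generator of $C(c)$, we require $v$ to be the negative gradient of a Morse--Smale function on $\SO(3)$. A \emph{framed trajectory} is a solution, in temporal gauge, of
\begin{equation}\label{trajectory}
\dot A=-\nabla\CS_\pi(A),\qquad \dot g=v(A,g).
\end{equation}

Let $\widetilde C(c)$ be generated by the zeros of $v$ lying over generators of $C(c)$. Its grading $\gr$ is the Floer grading plus the Morse index. The second equation in \eqref{trajectory} is an ordinary differential equation on a compact manifold, and it does not affect the first. A nonconstant trajectory is embedded in $\B$, so a generic $v$ makes the spaces of framed trajectories transverse. They break and glue as in (F3). Counting rigid ones makes $\widetilde C(c)$ a complex.

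\begin{lemma}\label{local}
If $\widetilde C(c)$ is acyclic for every $c$, then $I_*(Y;\F_2)=0$.
\end{lemma}

\begin{proof}
Filter $\widetilde C(c)$ by the Floer grading. Transport along a trajectory induces an isomorphism on the homology of the fiber, and each $H_j(\SO(3);\F_2)$ has dimension at most one. So the spectral sequence has
$$E^2_{i,j}=H_i(C(c))\otimes H_j(\SO(3);\F_2).$$
If $i$ were the lowest degree with $H_i(C(c))\neq0$, then $E^2_{i,0}$ would survive. Hence every $C(c)$ is acyclic. These complexes are the graded pieces of the filtration of the Floer complex by $\CS_\pi$, and that filtration is finite in each degree.
\end{proof}

\section{A coupled functional}\label{Sec-functional}

Let $J\subset Y$ be a knot which normally generates $\pi_1(Y)$, and put $\Pi=\pi_1(Y\setminus J)$. Fix a tubular neighborhood $S^1\times D^2$ of $J$ which misses $y_0$. Denote its meridian and longitude by $\mathsf m$ and $\mathsf l$. Fix a $2$--form $\omega$ of integral $1$ supported in the interior of $D^2$.

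For $\varphi\in\Omega^1(Y;\pp)$, consider the $G$--connection $\mathbb A=A+\zeta\varphi$. Since $\kk$ and $\pp$ are orthogonal under the trace form and $[\pp,\pp]\subset\kk$, we have
$$\CS(\mathbb A)=\CS(A)-\tfrac{\epsilon}{2}\langle\varphi,*d_A\varphi\rangle.$$
Let $H$ denote the holonomy of $\mathbb A$ around the circles $S^1\times\{z\}$, and define
$$h(A,\varphi)=\zeta^{-1}\int_{D^2}\left(\tr H-\tr H^{-1}\right)\omega.$$
This function is real, and is invariant under $G$--valued gauge transformations. It is odd in $\varphi$, because reversing $\varphi$ replaces $H$ by $(H^{\mathrm T})^{-1}$.

As is usual when flat connections are treated as monopoles (compare \cite{Ha}), we fix the gauge in the $\pp$--directions with a Lagrange multiplier $\xi\in\Omega^0(Y;\pp)$. For $\psi=(\xi,\varphi)$, put
$$D_A\psi=-\epsilon\,(d_A^*\varphi,\ d_A\xi+*d_A\varphi),\qquad Q(A,\psi)=\tfrac12\langle\psi,D_A\psi\rangle.$$
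The operator $D_A$ is real, self-adjoint and of Dirac type. For $\eta\in\R$, define
\begin{equation}\label{functional}
\mathcal F_\eta=\CS(A)+Q+\eta h=\big(\CS(\mathbb A)+\eta h\big)-\epsilon\langle d_A\xi,\varphi\rangle.
\end{equation}

Fix a nonempty $Z=Z_c$. Let $\U_r$ be the set of gauge classes of pairs $(A,\psi)$ such that $A$ is within $L^2_k$--distance $r$ of $Z$ and $\|\psi\|_{L^2_k}\leq r$. Here the Sobolev norms are defined with covariant derivatives.

\begin{lemma}\label{critical}
For small $r$, every critical point of $\mathcal F_\eta$ in $\U_r$ satisfies $\xi=0$ and $d_A^*\varphi=0$. Moreover, $\mathbb A$ is flat outside $S^1\times D^2$, and its holonomy $\rho\colon\Pi\to G$ satisfies
\begin{equation}\label{peripheral}
\rho(\mathsf m)=\exp\left(\pm\eta\zeta^{-1}\big(\rho(\mathsf l)+\rho(\mathsf l)^{-1}\big)_0\right).
\end{equation}
The subscript $0$ denotes the traceless part, and the sign depends only on orientations. If $\eta=0$, then $\mathbb A$ is flat on $Y$.
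\end{lemma}

\begin{proof}
Varying $\xi$ gives $d_A^*\varphi=0$. Next keep $\xi$ fixed, and vary $\mathbb A$ by the infinitesimal gauge transformation $\zeta\xi$. This means $\delta A=\epsilon[\varphi,\xi]$ and $\delta\varphi=d_A\xi$. The bracketed term in \eqref{functional} does not change. Since $\operatorname{ad}\xi$ is symmetric, criticality gives
$$\|d_A\xi\|^2+\epsilon\|[\varphi,\xi]\|^2=0.$$
Connections in $Z$ have large holonomy, so they have no nonzero parallel sections of $\pp$. Hence $\|d_A\xi\|\geq c_0\|\xi\|$ near $Z$, for some $c_0>0$. As $\varphi$ is small in $C^0$, we obtain $\xi=0$.

It follows that $\mathbb A$ is a critical point of $\CS(\mathbb A)+\eta h$. The rest is Floer's calculation, as in \cite{BD}. The critical point equation is
$$F_{\mathbb A}=\pm\eta\zeta^{-1}(H+H^{-1})_0\,\omega.$$
This curvature has no component along $S^1$, so $H$ is parallel on $S^1\times D^2$. The curvature is thus a parallel endomorphism times $\omega$, and integration over $D^2$ gives \eqref{peripheral}.
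\end{proof}

\begin{definition}
We call $Z$ \emph{$G$--rigid} if no holonomy representation $\Pi\to\pi_1(Y)\to\SO(3)$ of a connection in $Z$ is a limit of Zariski dense representations $\Pi\to G$.
\end{definition}

\begin{lemma}\label{dichotomy}
Suppose that $Z$ is $G$--rigid. Then, for small $r$:
\begin{enumerate}
\item the critical set of $\mathcal F_0$ in $\U_r$ is $Z\times\{0\}$;
\item for $0<|\eta|\leq1$, the functional $\mathcal F_\eta$ has no critical point in $\U_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a critical point in $\U_r$, and let $\rho$ be its holonomy. Then $\rho$ is close to the holonomy $\rho_0$ of a connection in $Z$. By compactness of $Z$ and Lemma \ref{algebra}, it preserves a symmetric form close to the standard one.

Suppose that $\eta=0$. The form extends to an $\mathbb A$--parallel field $S$ of complex symmetric matrices on $Y$, uniformly close to the identity. Being parallel means $d_AS=\zeta(\varphi S+S\varphi)$. Let $\varphi_1,\varphi_2,\varphi_3$ be the components of $\varphi$ in an orthonormal frame. Integration by parts gives
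$$0=\int_Y\tr(S\,d_A^*\varphi)=2\zeta\int_Y\sum_i\tr(S\varphi_i^2).$$
The real part of $S$ is positive definite, so $\varphi=0$. Hence $A$ is flat, and it lies in $Z$.

Suppose that $0<|\eta|\leq1$. Every element of $\rho(\Pi)$ has determinant $1$ and preserves a nondegenerate symmetric form. Its eigenvalues therefore have the form $u,1,u^{-1}$. Since $J$ normally generates $\pi_1(Y)$, the rotation $\rho_0(\mathsf l)$ is nontrivial. So for $\rho(\mathsf l)$, the number $b=(u+u^{-1}-2)/3$ satisfies $0<|b|<2$. The matrix $(\rho(\mathsf l)+\rho(\mathsf l)^{-1})_0$ has eigenvalues $b,-2b,b$. By \eqref{peripheral}, $\rho(\mathsf m)$ has no eigenvalue $1$, which is a contradiction.
\end{proof}

\section{Spectral boundary conditions}\label{Sec-spectral}

We will let $\psi$ evolve over a finite time interval. This section constructs boundary conditions for it.

Let $\widetilde Z\subset\widetilde\B$ be the preimage of $Z$. Choose $q$ based loops which generate $\pi_1(Y)$. Their holonomies, read in the frame $g$, define a smooth map
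$$\Phi\colon\widetilde\B\to\SO(3)^q.$$
It maps $\widetilde Z$ homeomorphically onto a union of components of a real algebraic set. So there is a compact submanifold $W\subset\SO(3)^q$ of codimension zero which contains $\Phi(\widetilde Z)$ in its interior and retracts onto it. Approximate the retraction $W\to\widetilde Z$ by a smooth map $\sigma\colon W\to\widetilde\B$, locally represented by smooth families of smooth connections. Write $D_w$ for the operator associated with $\sigma(w)$.

If the approximation is close enough, then $Z$ has a neighborhood $\mathcal V\subset\B$ with the following property. For every $(A,g)$ over $\mathcal V$, the point $w=\Phi(A,g)$ lies in the interior of $W$, and $A$ lies in a Coulomb slice at $\sigma(w)$. In that gauge,
\begin{equation}\label{close}
\|D_A-D_w\|_{L^2\to L^2}<1.
\end{equation}
The Coulomb gauge is unique up to $\pm1$, which acts trivially on $\pp$. We use it to identify the spaces on which $D_A$ and $D_w$ act. The identification is smooth, and it remains valid if $w$ is moved slightly.

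The family $\{D_w\}$ has an index in $KO^1(W)=[W,U/O]$ \cite{AS,APS}.

\begin{lemma}\label{odd}
The index of the family $\{D_w\}$ has finite odd order.
\end{lemma}

\begin{proof}
A family of framed connections determines an $\SU(2)$--bundle $\mathbb E$ over $W\times Y$, trivialized over $W\times\{y_0\}$. A degree one map $Y\to S^3$ has contractible mapping cone. Hence $\mathbb E$ is pulled back from $W_+\wedge S^3$, and is classified by an element
$$x\in[W,\Omega^3B\SU(2)]=[W,\Omega^2S^3].$$
We divided only by gauge transformations of degree zero, so $x$ lifts to the universal cover of $\Omega^2S^3$. Thus it induces zero on $H^1$. The inclusion $S^3\to\SU$ and Bott periodicity give a homomorphism
$$\kappa\colon[W,\Omega^2S^3]\to[W,U]\cong\widetilde K(W_+\wedge S^3),$$
and $\kappa(x)$ pulls back to $[\mathbb E]-2\in K(W\times Y)$.

We first show that $2d\,\kappa(x)=0$ for some odd $d$. The argument is the classical one for James's exponent theorem. After localization at $2$, there is a fibration \cite{Ja}
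$$S^2\xrightarrow{\ \mathrm E\ }\Omega S^3\xrightarrow{\ \mathrm H\ }\Omega S^5.$$
Let $f$ be a reflection of $S^2$. Since $f\wedge f$ has degree $1$, naturality gives $\mathrm H\circ\Omega\Sigma f\simeq\mathrm H$. On the other hand, $\Sigma f$ is homotopic to inversion in the group $S^3$, so it induces $-1$ on $[W,\Omega^2S^3]$. The homomorphism $\mathrm H_*\colon[W,\Omega^2S^3]\to[W,\Omega^2S^5]$ therefore kills $2x$. By exactness, $2dx=\mathrm E_*y$ for some odd $d$ and some $y\in[W,\Omega S^2]$.

The composite $S^2\to\Omega S^3\to\Omega\SU\simeq BU$ factors through $BU(1)$ up to homotopy. Hence $\kappa(\mathrm E_*y)$ factors through $U(1)\subset U$, and is determined by its effect on $H^1$. That effect is $2d$ times the effect of $\kappa(x)$, which is zero. So $2d\,\kappa(x)=0$.

The real representations $\C^2$ and $\pp$ of $\SU(2)$ define elements of $\pi_3(O)=\Z$. Their complexifications have Dynkin indices $2$ and $20$, so the second element is ten times the first. Let $\mathbb E_\R$ and $\mathbb E_\pp$ be the associated real bundles. Then, in $KO(W\times Y)$,
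$$d\,([\mathbb E_\pp]-5)=10d\,([\mathbb E_\R]-4)=0.$$
The family index is an additive function of the class of the coefficient bundle, and it vanishes for a trivial bundle. So $d$ kills the index of $\{D_w\}$.
\end{proof}

\begin{lemma}\label{degree}
There are a compact smooth manifold $N$ with $\dim N=\dim W$ and a smooth map $p\colon(N,\partial N)\to(W,\partial W)$ with the following properties. Every interior regular value of $p$ has an odd number of preimages, and the family $\{D_{p(n)}\}$ has index zero in $KO^1(N)$.
\end{lemma}

\begin{proof}
Take an odd $d$ which kills the index. Let $X$ be the identity component of the homotopy fiber of $d\colon U/O\to U/O$. The index lifts to a map $W\to X$. The space $X$ is simply connected, and its homotopy groups are finite of odd order. Hence $\Omega X$ has the $\F_2$--homology of a point.

Let $W'\to W$ be the pullback of the path fibration of $X$. The index vanishes on $W'$. The projection is an isomorphism on $\F_2$--homology, also relative to $\partial W$ and its preimage. Lift the class $[W,\partial W]$ to $W'$, and represent the lift by a manifold using Thom's theorem \cite{Th}. Project to $W$ and smooth the resulting map.
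\end{proof}

\begin{lemma}\label{sections}
There are smooth families of closed subspaces $E^+_n$ and $E^-_n$ of $L^2$, for $n\in N$, a number $R$, and an integer $m\geq1$, such that the following hold.
\begin{enumerate}
\item The space $E^\pm_n$ contains every eigenvector of $\pm D_{p(n)}$ with eigenvalue at least $R$. It lies in the closed span of those with eigenvalue at least $2$.
\item Let $(A(t),g(t))$, $|t|\leq T$, be any path over $\mathcal V$, and suppose that $p(n_\pm)=\Phi(A(\pm T),g(\pm T))$. Then $d/dt+D_{A(t)}$, with the boundary conditions $\psi(\pm T)\in E^\pm_{n_\pm}$, is Fredholm of index $1-m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the existence of spectral sections, due to Melrose and Piazza \cite{MP}. We recall the argument for $E^+$, to make clear that it works over $\R$. Write $D=D_{p(n)}$.

Since the index vanishes, the bounded transform of $D$ is homotopic to an invertible family. The orthogonal projections which differ compactly from the positive spectral projection form a locally trivial bundle along the homotopy. So there is a continuous family $P$ of such projections for $D$. Its image is a trivial Hilbert bundle, by Kuiper's theorem. Remove sufficiently many initial vectors of a global orthonormal frame of the image. By compactness of $N$, the new $P$ is uniformly close to $0$ on the spectral range $\lambda\leq3$. For large $R$, it is uniformly close to $1$ on the range $\lambda\geq R-1$.

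Approximate $P$ by a smooth family of self-adjoint operators. Choose a cutoff $\gamma$ supported in $(2,R)$ and equal to $1$ on $[3,R-1]$. Let $\theta$ equal $1-\gamma^2$ on $[R-1,\infty)$ and $0$ elsewhere. Then $\gamma(D)P\gamma(D)+\theta(D)$ is close to $P$. Its spectral subspace for $(1/2,\infty)$ is the required $E^+_n$. The construction of $E^-_n$ is the same.

For (2), these are elliptic boundary conditions of Atiyah--Patodi--Singer type \cite{APS}. By Lemma \ref{odd}, there is no spectral flow around loops in $W$. So the eigenvalues of $D_w$ can be listed in nondecreasing order as continuous functions $\lambda_i(w)$, $i\in\Z$. Let $d^+(n)$ be the relative dimension of $E_n^+$ with respect to the span of eigenvectors with labels $i>0$. Define $d^-(n)$ in the same way, using $E_n^-$ and the labels $i\leq0$. These functions are locally constant. By removing more vectors over some components of $N$ in the construction above, we make them constant and negative.

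Deform the path $D_{A(t)}$ linearly to $D_{\Phi(A(t),g(t))}$. The spectral flow formula then gives the index $d^++d^-$. Put $m=1-d^+-d^-$.
\end{proof}

\section{Deforming an $\SO(3)$--representation}\label{Sec-deform}

We first state a more precise result and deduce the others from it.

\begin{theorem}\label{precise}
Let $J\subset Y$ normally generate $\pi_1(Y)$, and suppose that $Z_c$ is $G$--rigid. Then $\widetilde C(c)$ is acyclic for every sufficiently small regular $\pi$ and generic $v$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{criterion} and Corollary \ref{finite}]
Only finitely many $c$ need be considered, so one $\pi$ serves for all of them. If $I_*(Y;\F_2)\neq0$, then Lemma \ref{local} and Theorem \ref{precise} show that some $Z_c$ is not $G$--rigid. So some large representation $\rho_0$ of $\pi_1(Y)$ is a limit of Zariski dense representations of $\Pi$. By Lemma \ref{algebra}, the latter form an open semialgebraic subset of a neighborhood of $\rho_0$ in $\mathrm{Hom}(\Pi,G)$. The curve selection lemma gives the path in Theorem \ref{criterion}.

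For Theorem \ref{main}, take $Y=S^3_1(K)$, and let $J$ be the core of the surgery torus. Then $Y\setminus J\cong S^3\setminus K$. The knot $J$ is isotopic to a meridian of $K$, so it normally generates $\pi_1(Y)$. Theorem \ref{nonvanishing} supplies the remaining hypothesis.

Algebraic points are dense in $\mathrm{Hom}(\Pi,\SL(3,\R))$, so some Zariski dense representation has entries in a number field. By strong approximation \cite{We}, it reduces onto $\SL(3,\F_p)$ for all but finitely many primes which split completely in that field. This proves Corollary \ref{finite}.
\end{proof}

We now prove Theorem \ref{precise}. Write $Z=Z_c$, and fix the data $N$, $p$, $E^\pm$ and $m$ of Section \ref{Sec-spectral}.

For $L\geq1$, put $T=3+m(L+2)/2$. Let $\chi(t)$ equal $1$ for $|t|\leq T-2$ and $0$ for $|t|\geq T-1$. Let $b_1(t),\ldots,b_m(t)$ be bump functions with disjoint supports in $|t|\leq T-3$, each equal to $1$ on an interval of length $L$. All these functions pass between $0$ and $1$ monotonically, with a profile independent of $L$. For $\vec\eta\in\R^m$, put
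$$\eta(t)=\sum_j\eta_jb_j(t),\qquad|\vec\eta|=\max_j|\eta_j|.$$

The unknowns are a path $(A(t),g(t))$ for $t\in\R$, a path $\psi(t)$ for $|t|\leq T$, a vector $\vec\eta$, and two points $n_\pm\in N$. We require $(A,g)$ to converge to generators $\alpha$ and $\beta$ of $\widetilde C(c)$ at $-\infty$ and $+\infty$. In temporal gauge, the equations are
\begin{equation}\label{system}
\begin{aligned}
\dot A&=-\nabla\CS_\pi(A)-\chi(t)\nabla_AQ-\eta(t)\nabla_Ah,\\
\dot\psi&=-D_A\psi-\eta(t)\nabla_\psi h,\\
\dot g&=v(A,g),\\
p(n_\pm)&=\Phi(A(\pm T),g(\pm T)),\qquad\psi(\pm T)\in E^\pm_{n_\pm}.
\end{aligned}
\end{equation}
Since $Q$ is even in $\psi$ and $h$ is odd, the solutions are preserved by the involution
$$\tau\colon(\psi,\vec\eta)\mapsto(-\psi,-\vec\eta).$$

Call a solution \emph{$r$--small} if $(A(t),0)\in\U_r$ for all $t$, and $(A(t),\psi(t))\in\U_r$ for $|t|\leq T-1$. We fix $r$ so small that Lemma \ref{dichotomy} holds and the connections in $\U_r$ lie in $\mathcal V$. We impose one more condition on $r$. Where $\eta(t)=0$, the first equation shows that $\dot A$ is small in $C^0$ when $r$ and $\pi$ are small. The derivative $\dot D$ of $D_{A(t)}$ is an operator of order zero, linear in $\dot A$. So we may assume that $\|\dot D\|\leq1/2$ for $|t|\geq T-2$, for every $r$--small solution with small $\pi$.

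\begin{lemma}\label{energy}
For small $\pi$, every $r$--small solution has the following properties. The norm $\|\psi(t)\|$ is nondecreasing on $[-T,-T+2]$ and nonincreasing on $[T-2,T]$. Moreover,
\begin{equation}\label{bound}
\int_\R\left(\|\dot A\|^2+\chi\|\dot\psi\|^2\right)dt\leq\CS_\pi(\alpha)-\CS_\pi(\beta)+2m\,|\vec\eta|\,\sup_{\U_r}|h|.
\end{equation}
\end{lemma}

\begin{proof}
On $[-T,-T+2]$ we have $\dot\psi=-D_A\psi$. Put $\mu(t)=1-(t+T)/2$ and $f(t)=\langle\psi,(D_A+\mu)\psi\rangle$. Lemma \ref{sections}(1) and \eqref{close} give $f(-T)\leq0$. Also,
$$\dot f=-2\|(D_A+\mu)\psi\|^2+2\mu f+\langle\psi,(\dot D-\tfrac12)\psi\rangle\leq2\mu f.$$
So $f\leq0$, and hence $Q\leq0$, on this interval. By symmetry, $Q\geq0$ on $[T-2,T]$. The first assertion follows, since $\frac{d}{dt}\|\psi\|^2=-4Q$ on both intervals. We also obtain $\dot\chi Q\leq0$ everywhere.

Because $\chi=1$ on the support of $\eta(t)$, the equations give
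$$\frac{d}{dt}\big(\CS_\pi+\chi Q+\eta h\big)=-\|\dot A\|^2-\chi\|\dot\psi\|^2+\dot\chi Q+\dot\eta h.$$
Integrate, and use $\int|\dot\eta|\leq2m|\vec\eta|$.
\end{proof}

\begin{lemma}\label{confine}
There exist $\eta_*\in(0,1]$ and $L\geq1$ such that the following holds for all sufficiently small $\pi$. Every $r$--small solution with $|\vec\eta|\leq\eta_*$ is $(r/2)$--small and satisfies $|\vec\eta|<\eta_*$.
\end{lemma}

\begin{proof}
Consider $r$--small solutions with $|\vec\eta|\leq1$ and $\pi$ small. The first equation of \eqref{system} bounds the curvature on $\R\times Y$ pointwise. By Lemma \ref{energy}, $\|\psi(t)\|$ is bounded for all $|t|\leq T$. The holonomy terms are bounded in each Sobolev norm on bounded sets. Uhlenbeck's theorem and interior elliptic estimates therefore give $C^\infty$ bounds modulo gauge on time intervals of any fixed length. They hold for $A$ everywhere and for $\psi$ on $|t|\leq T-1$, uniformly in $L$.

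Take a sequence of such solutions with $\pi\to0$, $\vec\eta\to0$ and arbitrary $L$. The right side of \eqref{bound} tends to zero, since both limits approach $Z$. Any subsequential limit on unit intervals in $|t|\leq T-2$ is therefore stationary. It is a critical point of $\mathcal F_0$ in $\U_r$, so it lies in $Z\times\{0\}$ by Lemma \ref{dichotomy}(1). Thus $(A,\psi)$ approaches $Z\times\{0\}$ uniformly on $|t|\leq T-2$.

By monotonicity of $\|\psi\|$ on the end intervals, $\psi\to0$ in $L^2(Y)$ uniformly on $|t|\leq T$. The bounds above then give $\psi\to0$ in $C^\infty$ on $|t|\leq T-1$. Consequently, any limit of $A$ on unit intervals anywhere in $\R$ is stationary and flat, and lies in $Z$.

This shows that, for some $\eta_*$ and all small $\pi$, every $r$--small solution with $|\vec\eta|\leq\eta_*$ is $(r/2)$--small, whatever $L$ is. Fix this $\eta_*$.

If no $L$ has the second property, there are $r$--small solutions with $L\to\infty$, $\pi\to0$ and $|\vec\eta|=\eta_*$. For each of them, $\eta(t)$ is constantly $\eta_*$ or $-\eta_*$ on an interval of length $L$. The bound \eqref{bound} is independent of $L$. So these intervals contain unit subintervals on which the energy tends to zero. A limit is a critical point of $\mathcal F_{\pm\eta_*}$ in $\U_r$, contradicting Lemma \ref{dichotomy}(2).
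\end{proof}

Fix $\eta_*$ and $L$ as in Lemma \ref{confine}. Fix a regular $\pi$ so small that the lemma applies and all trajectories of $C(c)$ stay within $r/2$ of $Z$. Fix a generic $v$. Let $\mathcal M(\alpha,\beta)$ be the space of gauge classes of $r$--small solutions with $|\vec\eta|\leq\eta_*$ and limits $\alpha,\beta$.

We regard \eqref{system} as the zero set of a section of a Hilbert bundle. The connection on $\R\times Y$ and the field $\psi$ on $[-T,T]\times Y$ have class $L^2_{k+1}$, and $g$ has class $L^2_1$. The boundary conditions on $\psi$ are built into the configuration space, using the Coulomb identification. Up to compact terms, the linearization has four diagonal blocks:
\begin{itemize}
\item the framed trajectory equations, of index $\gr\alpha-\gr\beta$;
\item the variables $n_\pm$ with their matching conditions, of index $0$;
\item the equation for $\psi$, of index $1-m$;
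\item the variable $\vec\eta$, of index $m$.
\end{itemize}
So the section is Fredholm of index $\gr\alpha-\gr\beta+1$.

\begin{lemma}\label{moduli}
After an arbitrarily small $\tau$--equivariant perturbation of \eqref{system}, the following hold.
\begin{enumerate}
\item If $\gr\beta=\gr\alpha+1$, then $\mathcal M(\alpha,\beta)$ is finite and $\tau$ acts freely on it.
\item If $\gr\beta=\gr\alpha$, then $\mathcal M(\alpha,\beta)/\tau$ is a $1$--manifold whose boundary is the set of fixed points of $\tau$. This set has odd cardinality if $\alpha=\beta$, and is empty otherwise.
\item The ends of this $1$--manifold correspond bijectively to the concatenations, in either order, of a rigid framed trajectory with a $\tau$--orbit as in \textup{(1)}.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Fixed points.} All our connections are irreducible, and $-1\in\SU(2)$ acts trivially on $\pp$. So a configuration is fixed by $\tau$ exactly when $\psi=0$ and $\vec\eta=0$. A fixed solution is thus a parametrized framed trajectory together with a choice of $n_\pm$. If $\gr\alpha\leq\gr\beta$, the trajectory must be constant, and $\alpha=\beta$.

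In the matching conditions, compose $\Phi$ with a small translation of $\SO(3)^q$, so that each of the finitely many points $\Phi(\alpha)$ becomes a regular value of $p$. The constant trajectory at $\alpha$ then gives $\#p^{-1}(\Phi(\alpha))^2$ fixed solutions. This number is odd by Lemma \ref{degree}.

At such a solution, the linearization splits according to the eigenvalues of $\tau$. The even part is an isomorphism, and the odd part has index $1$. Make the odd part surjective by adding a small linear map of finite rank in $(\psi,\vec\eta)$, multiplied by an invariant cutoff. Near each of these solutions, $\mathcal M(\alpha,\alpha)$ is then an arc on which $\tau$ acts as a reflection.

\emph{Free points.} We use equivariant perturbations which depend only on the restriction of a configuration to $|t|\leq T+1$, and which alter the equations only there. The same perturbation is used for all $\alpha$ and $\beta$. The two perturbations already made can be taken of this form. The remaining ones are supported away from the fixed locus. They are sums of terms of finite rank, each a cutoff function times a smooth section in a local slice.

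These perturbations suffice for transversality at a free solution. Indeed, an element of the cokernel orthogonal to all of them vanishes on $|t|<T+1$. On each end, its component dual to the frame equation solves a linear ordinary differential equation, so it vanishes. Its remaining component then solves the adjoint of the linearized trajectory equation, and vanishes by unique continuation. By the Sard--Smale theorem, a small generic perturbation makes all free solutions regular. In particular, $\mathcal M(\alpha,\beta)$ is empty when $\gr\beta\geq\gr\alpha+2$.

\emph{Compactness.} We have the interior estimates from the proof of Lemma \ref{confine}, the elliptic boundary estimates for $\psi$, and compactness of $N$ and $\SO(3)$. Outside a compact time interval, the equations are \eqref{trajectory}. Hence every sequence in $\mathcal M(\alpha,\beta)$ has a subsequence converging to a chain which consists of one solution and finitely many nonconstant framed trajectories. All breaking occurs at generators of $\widetilde C(c)$.

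Apply the same argument to perturbations tending to zero. Lemma \ref{confine} then shows that, for a small perturbation, all solutions stay a definite distance from the boundary of the region defined by $r$--smallness and $|\vec\eta|\leq\eta_*$. So these inequalities contribute no boundary.

Each nonconstant framed trajectory lowers the grading by at least one. Therefore no breaking occurs in case (1). In case (2), a broken chain consists of one rigid trajectory and one solution as in (1), which is free and regular.

Conversely, every such chain glues to exactly one end. The gluing takes place on a long neck where the equations are \eqref{trajectory}, at a nondegenerate rest point, and both pieces are regular. So the gluing argument for continuation maps \cite[Chapters 4 and 5]{Do} applies. The glued solutions are $r$--small by the choice of $\pi$. Passing to the quotient by $\tau$ gives (2) and (3).
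\end{proof}

Define a map $\Gamma\colon\widetilde C(c)\to\widetilde C(c)$ of degree one by
$$\Gamma\alpha=\sum_{\gr\beta=\gr\alpha+1}\#\big(\mathcal M(\alpha,\beta)/\tau\big)\cdot\beta.$$
Each $1$--manifold in Lemma \ref{moduli}(2) has an even total number of ends and boundary points. If $\partial$ denotes the differential of $\widetilde C(c)$, this says that
$$\partial\Gamma+\Gamma\partial=\mathrm{id}$$
over $\F_2$. Hence $\widetilde C(c)$ is acyclic, and Theorem \ref{precise} is proved.

\section{Further discussion}\label{Sec-discussion}

The perturbation $h$ exists because $g\mapsto(g^{\mathrm T})^{-1}$ is an outer automorphism of $G$, so that there are class functions which are odd under it. For $\SL(2,\R)$ and $\SU(2,1)$, the Cartan involution is inner, and the argument does not apply.

\begin{question}
Does every nontrivial knot group have a Zariski dense representation in $\SU(2,1)$, the remaining real form of $\SL(3,\C)$?
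\end{question}

The proof shows that one of the two conclusions of Lemma \ref{dichotomy} fails for some $Z_c$, but it does not say which. In particular, the path in Theorem \ref{main} might consist of representations of $\pi_1(S^3_1(K))$.

\begin{question}
Can the path in Theorem \ref{main} always be chosen so that its character is nonconstant on the peripheral subgroup?
\end{question}

\begin{question}
Does Theorem \ref{main} hold for every knot in an integral homology $3$--sphere whose exterior is irreducible and has incompressible boundary?
\end{question}

\end{document}
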